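\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\fd}{fd}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\Stable}{Stable}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bQ}{\overline{\mathcal{Q}}}
\newcommand{\cB}{\mathcal{B}}
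\newcommand{\D}{\mathrm{D}}
\newcommand{\bBP}{\overline{BP}}

\title{Chromatic convergence for spaces and Johnson's question}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the $p$-local suspension spectrum of every space is the limit of its chromatic tower, at a rate that does not depend on the space, and that $L_n$ detects the stable homotopy groups of every space through degree $n$. We also prove that the $BP$-homology of every space satisfies chromatic convergence in the stable category of $BP_*BP$-comodules. The latter follows from a vanishing theorem for local cohomology, whose first case answers a question of Johnson: if $X$ is a space, then no nonzero element of $BP_n(X)$ is killed by a power of $v_n$.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Chromatic homotopy theory replaces a $p$-local spectrum by the tower of its localizations $L_n$, and a $BP_*BP$-comodule by an algebraic tower of the same shape. In both settings one needs to know when the tower converges. Hopkins and Ravenel proved that it does for finite spectra \cite{Rav92}, and Barthel extended this to connective spectra whose $BP$-homology has finite projective dimension \cite{Bar16}. Barthel and Heard \cite{BH} established the algebraic counterpart, for comodules of finite projective dimension, in the stable category $\Stable_{BP_*BP}$.

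Some hypothesis is necessary, since every $L_n$ kills $H\F_p$. However, finite projective dimension already fails for the $BP$-homology of $K(\Z/p,2)$ \cite{JW77}. The purpose of this paper is to show that for spaces no hypothesis is needed. This settles three related problems.
\begin{enumerate}
\item \emph{The chromatic tower of a suspension spectrum.} Hopkins and Ravenel \cite{HR92} showed that suspension spectra are harmonic, that is, local with respect to the wedge of all Morava $K$-theories of finite height. A harmonic spectrum need not be the limit of its chromatic tower \cite{Bar16}, and to our knowledge it has remained open whether suspension spectra are.
\item \emph{Torsion in the $BP$-homology of a space.} Ravenel and Wilson proved the Conner--Floyd conjecture by showing that the fundamental class in $BP_nK(\Z/p,n)$ has annihilator $I_n=(p,v_1,\ldots,v_{n-1})$; see \cite{RW80}, and \cite{JW85} for $p=2$. D.~C.~Johnson asked whether, for an arbitrary space $X$, every nonzero element of $BP_nX$ supports infinitely many multiplications by $v_n$. The question is recorded in Hovey's problem list \cite{HovList}.
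\item \emph{The chromatic spectral sequence.} The spectral sequence of Miller, Ravenel, and Wilson \cite{MRW} is constructed in \cite{BH} for an arbitrary comodule. It was known to converge to the Adams--Novikov $E_2$-term only under finiteness hypotheses of the above kind.
\end{enumerate}

\subsection*{Main results}
Our first result is proved as Theorem~\ref{thm:top}.

\begin{thm*}[Chromatic convergence for spaces]
For every pointed space $X$, the natural map
\[
\Sigma^\infty X_{(p)}\longrightarrow \lim_n L_n\Sigma^\infty X
\]
is an equivalence. Moreover, $\pi_k\Sigma^\infty X_{(p)}\to\pi_kL_n\Sigma^\infty X$ is injective for $k\le n$.
\end{thm*}

The convergence is uniform. Given $k\le m$, there is an $n$ such that, for all spaces $X$ at once, $\pi_k\Sigma^\infty X_{(p)}$ is the image of $\pi_kL_n\Sigma^\infty X\to\pi_kL_m\Sigma^\infty X$. The theorem contains both of the results of Hopkins and Ravenel mentioned above.

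The second result, Corollary~\ref{cor:johnson}, gives a positive answer to Johnson's question.

\begin{thm*}[Johnson's question]
If $X$ is a space and $0\ne x\in BP_kX$ with $k\le n$, then the annihilator of $x$ is contained in $I_n$. In particular, $v_n^ax\neq0$ for all $a\ge 0$.
\end{thm*}

The bound $k\le n$ is optimal in both theorems, as the $E(n)$-acyclic space $K(\Z/p,n+1)$ shows. Johnson's question is the case $j=0$ of the following statement about local cohomology, which we prove in Theorems~\ref{thm:vanishing} and~\ref{thm:alg}.

\begin{thm*}[Algebraic chromatic convergence for spaces]
For every space $X$ and all $j,n\ge0$, the natural map
\[
H^j_{I_{n+1}}(BP_*X)\longrightarrow H^j_{I_n}(BP_*X)
\]
is zero in degrees at most $n$. Consequently $BP_*X\simeq\lim_nL_nBP_*X$ in $\Stable_{BP_*BP}$, and the chromatic spectral sequence of $BP_*X$ converges to $\Ext_{BP_*BP}(BP_*,BP_*X)$.
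\end{thm*}

The proofs begin with the observation that a homology class of $X$ is detected by a character, and that a character is the same as a map from $X$ to an infinite loop space of a Brown--Comenetz dual. Let $C_{n-1}BP$ be the fiber of $BP\to L_{n-1}BP$. We show that the space classifying characters of $\pi_n(C_{n-1}BP\wedge X)$ has flat $BP$-homology, concentrated in even degrees. The first theorem then follows from a parity argument.

The space classifying characters of $BP_nX$ does not have flat homology. We resolve it by a cosimplicial space whose terms do, and prove that the resulting cochain complex of flat $BP_*$-modules is exact below degree $n$. Every nonzero class in $BP_nX$ is thereby detected in a module of flat dimension at most $n$, and such a module has no $I_{n+1}$-torsion.

\subsection*{Relation to other work}
Our main input is the computation of the homology of the spaces in the $\Omega$-spectrum for $BP$ by Wilson \cite{Wil73} and Ravenel--Wilson \cite{RW77}. The idea of resolving a space by such spaces in order to study its suspension spectrum is due to Hopkins and Ravenel \cite{HR92}, and the passage from $BP$-homology to homotopy in Section~\ref{sec:top} follows their proof of chromatic convergence. Unstable restrictions on the $BP$-\emph{co}homology of spaces have been studied extensively, see \cite{Wil75,BJW,RWY}.

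The functor $V$ of Section~\ref{sec:V} is a form of the functor used by Bendersky, Curtis, and Miller \cite{BCM} to define unstable comodules. Proposition~\ref{prop:W} is a variant of Wilson's theorem on the spaces of $BP\langle n\rangle$ \cite{Wil75} and of results of Hopkins--Hunton \cite{HH} and Hunton--Turner \cite{HT} on Landweber exact spectra. Lemma~\ref{lem:acyclic} is a comodule version of the acyclicity lemma of Peskine and Szpiro \cite{PS}. Earlier algebraic convergence theorems are due to Goerss \cite{Goe}. Of the other questions discussed in \cite{BH}, the generating hypothesis is studied in \cite{MX} and chromatic splitting in coheight one in \cite{BMR}; we use neither. See \cite{BB} for general background.

\subsection*{Conventions}
We fix a prime $p$ and localize all spectra at $p$. Spaces are pointed and homology is reduced; we write $X$ for $\Sigma^\infty X$ when no confusion can arise. The $v_i$ are the Hazewinkel generators, $v_0=p$, and $I_n=(v_0,\ldots,v_{n-1})$. We set $K(0)_*=\Q$ and $K(t)_*=\F_p[v_t^{\pm1}]$ for $t\geq 1$.

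Modules and comodules are graded. Unadorned $\otimes$, $\Tor$, and $\Ext$ are formed over $BP_*$, the tensor product being underived, and $\fd$ denotes flat dimension over $BP_*$. We write $\pi^s$ for the cohomology of a cosimplicial module.

We regard $BP$ as an $\mathbb{E}_4$-ring \cite{BM} and work in the $\infty$-category of $BP$-module spectra. A module or spectrum is \emph{even} if it, or its homotopy, is concentrated in even degrees. The Pontryagin dual of a module $N$ is $N^\vee$, with $(N^\vee)_i=\Hom(N_{-i},\Q/\Z_{(p)})$. The Brown--Comenetz dual of a module spectrum $B$ is $B^\vee$. Thus $\pi_*(B^\vee)=(\pi_*B)^\vee$, and characters of $\pi_n(B\wedge X)$ correspond to maps $X\to\Sigma^nB^\vee$, or equivalently to module maps $BP\wedge X\to\Sigma^nB^\vee$.

\section{Local cohomology and flat comodules}\label{sec:comod}

In this section we collect the commutative algebra that we need. The aim is a criterion for the exactness of a complex of divided powers.

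\subsection{Recollections}
Let $\check C_n$ be the tensor product of the complexes $BP_*\to v_i^{-1}BP_*$ for $0\le i<n$. Explicitly,
\[
\check C_n^j=\bigoplus_{S\subseteq\{0,\ldots,n-1\},\ |S|=j}v_S^{-1}BP_*,\qquad v_S=\prod_{i\in S}v_i.
\]
The local cohomology of a module $M$ is $H^j_{I_n}(M)=H^j(\check C_n\otimes M)$, and the projection $\check C_{n+1}\to\check C_n$ induces $H^j_{I_{n+1}}(M)\to H^j_{I_n}(M)$. Since $v_0,\ldots,v_{n-1}$ is a regular sequence, the only cohomology of $\check C_n$ is $BP_*/I_n^\infty$ in degree $n$. Hence $H^j_{I_n}(M)\cong\Tor_{n-j}(BP_*/I_n^\infty,M)$, and so
\begin{equation}\label{eq:depth}
H^j_{I_{n+1}}(M)=0\quad\text{if}\quad \fd M\le n-j.
\end{equation}

Every $BP_*BP$-comodule is a filtered colimit of finitely presented comodules \cite[Sec.~1.4]{Hov04}. By Landweber's filtration theorem \cite{Lan}, each of these has a finite filtration whose quotients are suspensions of modules $BP_*/I_m$ with $m<\infty$. The following consequences are well known.

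\begin{lem}\label{lem:comod}
Let $M$ be a bounded below comodule and let $t,r\ge0$.
\begin{enumerate}
\item $\Tor_s(K(t)_*,M)=0$ for $s>t$.
\item If $I_tM=0$, then $v_t^{-1}M$ is flat over $v_t^{-1}BP_*/I_t$. The functor $K(t)_*\otimes-$ is exact on such comodules, and $K(t)_*\otimes M=0$ implies $v_t^{-1}M=0$.
\item If $\Tor_s(\F_p,M)=0$ for all $s>r$, then $\fd M\le r$.
\end{enumerate}
\end{lem}
\begin{proof}
For (1) we may assume $M=BP_*/I_m$. The Koszul complex of $v_0,\ldots,v_{m-1}$ on $K(t)_*$ is acyclic if $m>t$, and has length at most $t$ otherwise.

In (2), $M$ is a filtered colimit of finitely presented comodules killed by $I_t$. Their filtration quotients have $m\ge t$, so become free or zero after inverting $v_t$. This gives flatness, and exactness follows. Suppose $v_t^{-1}M\ne0$. The $v_t$-power torsion is a subcomodule, so we may assume that it is zero. A nonzero element of lowest degree is then primitive, and by flatness its annihilator is $I_t$. Thus $M$ contains a suspension of $BP_*/I_t$ as a subcomodule, and $K(t)_*\otimes M\neq0$ by exactness.

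For (3), let $s>r$. The group $\Tor_s(\Z_{(p)},M)$ has no $p$-torsion because $\Tor_{s+1}(\F_p,M)=0$, and it is rationally zero by (1). So it vanishes. It follows that $\Tor_s(A,M)=0$ for every $\Z_{(p)}$-module $A$ on which $v_1,v_2,\ldots$ act trivially. Now let $N$ be bounded below. In any fixed degree, $\Tor_s(N,M)$ is unchanged if we replace $N$ by $N/N_{\ge e}$ for $e$ large, and this quotient is a finite extension of such modules $A$. Hence $\Tor_s(N,M)=0$, and the case of general $N$ follows by passing to colimits.
\end{proof}

\subsection{An acyclicity lemma}
For the rest of this section, all comodules are bounded below. A comodule is called flat if it is flat over $BP_*$.

\begin{lem}\label{lem:acyclic}
Let $A^0\to A^1\to\cdots$ be a complex of flat comodules. If $H^s(K(t)_*\otimes A)=0$ whenever $s+t<m$, then $H^s(A)=0$ for $s<m$.
\end{lem}
\begin{proof}
We show by descending induction on $t$ that $H^s(A/I_t)=0$ whenever $s+t<m$. For $t\ge m$ there is nothing to prove. By flatness, there is a short exact sequence
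\[
0\to A/I_t\xrightarrow{v_t}A/I_t\to A/I_{t+1}\to0.
\]
If $s+t<m$, then $H^{s-1}(A/I_{t+1})=0$ by induction, so $v_t$ acts injectively on $H^s(A/I_t)$. By Lemma~\ref{lem:comod}(2) we have $K(t)_*\otimes H^s(A/I_t)\cong H^s(K(t)_*\otimes A)=0$, and therefore $v_t^{-1}H^s(A/I_t)=0$.
\end{proof}

For a flat even module $P$, let $\D^rP=(P^{\otimes r})^{\Sigma_r}$ be its $r$th divided power. Flat modules are filtered colimits of finitely generated free ones. Hence $\D^rP$ is flat and its formation commutes with base change. In particular, $\D^rP$ is a comodule if $P$ is.

\begin{lem}\label{lem:divided}
Let $P^\bullet$ be a cosimplicial flat even comodule such that $\pi^s(K(t)_*\otimes P^\bullet)=0$ whenever $s+t<n$.
\begin{enumerate}
\item For $r\ge1$ and $s<n$ we have $\pi^s\D^rP^\bullet=0$.
\item If in addition $\pi^0(K(t)_*\otimes P^\bullet)=0$ for all $t$, then $\pi^n\D^rP^\bullet=0$ for $r\ge2$.
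\end{enumerate}
\end{lem}
\begin{proof}
Let $R^\bullet$ be a cosimplicial even module over the graded field $K(t)_*$ with $\pi^sR^\bullet=0$ for $s<c$. Its normalization is chain homotopy equivalent to its cohomology. By the Dold--Kan correspondence, $R^\bullet$ is therefore cosimplicially homotopy equivalent to a cosimplicial module that vanishes in degrees below $c$. Any functor applied degreewise preserves cosimplicial homotopies, so in computing $\pi^*\D^rR^\bullet$ we may assume that $R^s=0$ for $s<c$.

It is then clear that $\pi^s\D^rR^\bullet=0$ for $s<c$. Moreover, $\pi^c\D^rR^\bullet$ embeds in $\pi^c((R^\bullet)^{\otimes r})$, since both are groups of cocycles. By the Eilenberg--Zilber theorem the latter vanishes if $c<rc$, that is, if $c\ge1$ and $r\ge2$.

Now take $R^\bullet=K(t)_*\otimes P^\bullet$. For (1), use $c=n-t$ for $t<n$ and apply Lemma~\ref{lem:acyclic} with $m=n$. For (2), use $c=\max(n-t,1)$. This shows that $\pi^s(K(t)_*\otimes\D^rP^\bullet)=0$ whenever $s+t\le n$, and Lemma~\ref{lem:acyclic} applies with $m=n+1$.
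\end{proof}

\section{Unstable cooperations}\label{sec:V}

In this section we construct an exact functor $V$ from even $BP_*$-modules to comodules, and bound the flat dimension of its values on certain Pontryagin duals. The bound $k\le n$ in the main theorems comes from this estimate.

\subsection{The ring of unstable cooperations}
Write $\underline{BP}_{2j}=\Omega^\infty\Sigma^{2j}BP$, and let $\cQ^j$ be the module of indecomposables of the augmented algebra $BP_*((\underline{BP}_{2j})_+)$. The multiplication of $BP$ makes $\cQ=\bigoplus_{j\in\Z}\cQ^j$ a commutative ring. It has two gradings: the homological \emph{degree}, and the \emph{weight} $j$. It also has two $BP_*$-algebra structures. The left one comes from the coefficients. The right one sends $w\in BP_{2i}=\pi_0\underline{BP}_{-2i}$ to $[w]-[0]\in\cQ^{-i}$, and multiplication by this element is the map induced by $w\colon\Sigma^{2i}BP\to BP$. We write $v_i$ and $w_i$ for the left and right images of the Hazewinkel generators.

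\begin{thm}[Wilson, Ravenel--Wilson]\label{thm:RW}
\leavevmode
\begin{enumerate}
\item For every $j\in\Z$, the algebra $BP_*((\underline{BP}_{2j})_+)$ is the tensor product of the group ring of $\pi_0\underline{BP}_{2j}$ and a polynomial algebra on generators of even degree.
\item The $\Z_{(p)}$-algebra $\cQ$ classifies triples $(F,F',b)$, where $F$ and $F'$ are $p$-typical formal group laws and $b\colon F\to F'$ is a homomorphism, not necessarily invertible. The left and right algebra structures classify $F$ and $F'$. The coefficient of $x^i$ in $b(x)$ has degree $2i$ and weight $1$.
\end{enumerate}
\end{thm}

Part (1) is proved in \cite{Wil73} and \cite{RW77}. Part (2) is obtained by passing to indecomposables in the presentation of the Hopf ring $BP_*\underline{BP}_{2*}$ in \cite[Cor.~4.7]{RW77}; see also \cite{BJW}. Composing $b$ with strict isomorphisms of its source or of its target gives $\cQ$ two commuting $BP_*BP$-comodule structures. The first preserves weights and the second preserves degrees.

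The next result is close to the analysis of $\cQ$ in \cite[Sec.~4]{RW77}. We include a proof, since we need flatness on both sides. Let
\[
\cB=\Z_{(p)}[v_1,v_2,\ldots,w_1,w_2,\ldots,\beta_0,\beta_1,\ldots],
\]
where $v_i$, $w_i$, and $\beta_l$ have (degree, weight) equal to $(2p^i-2,0)$, $(0,1-p^i)$, and $(2p^l,1)$.

\begin{prop}\label{prop:Q}
There are elements $r_j\in\cB$ of degree $2p^j$ and weight $1$, for $j\ge1$, such that $\cQ\cong\cB/(r_1,r_2,\ldots)$. They form a regular sequence in $\cB/(p,v_1,v_2,\ldots)$. Moreover, $\cQ$ is flat both as a left and as a right $BP_*$-module.
\end{prop}
\begin{proof}
We use Cartier theory \cite[Ch.~V]{Haz}. Let $\mathbf f$ be the Frobenius operator on $p$-typical curves. The Cartier module of $F$ is generated by the curve $x$, subject to the single relation $\mathbf fx=\sum^F_{i\ge1}v_ix^{p^{i-1}}$. A homomorphism $F\to F'$ is therefore the same as a $p$-typical curve $b(x)=\sum^{F'}_{l\ge0}\beta_lx^{p^l}$ for which the $p$-typical curve
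\[
(\mathbf fb)(x)-_{F'}\sum\nolimits^{F'}_{i\ge1}b(v_ix^{p^{i-1}})=\sum\nolimits^{F'}_{j\ge1}r_jx^{p^{j-1}}
\]
vanishes. This equation defines the $r_j$. Rescaling the coordinates of $F$ and $F'$ shows that they have the stated degree and weight.

In characteristic $p$ we have $(\mathbf fb)(x^p)=[p]_{F'}(b(x))$. Thus
\begin{align*}
\sum\nolimits^{F'}r_jx^{p^j}&\equiv[p]_{F'}(b(x))&&\bmod (p,v_1,v_2,\ldots),\\
\sum r_jx^{p^j}&\equiv-\sum\nolimits_{i\ge1,\,l\ge0}\beta_lv_i^{p^l}x^{p^{i+l}}&&\bmod (p,w_1,w_2,\ldots).
\end{align*}
Consider a field-valued point of the first quotient of $\cB$, and let $w_h$ and $\beta_e$ be the first of the $w_i$ and of the $\beta_l$ that are nonzero there. The right hand side has leading term $w_h\beta_e^{p^h}x^{p^{h+e}}$, and it vanishes if $h$ or $e$ is infinite. So $r_1,\ldots,r_N$ vanish at this point if and only if $h+e>N$. Their zero locus is thus the union of the coordinate subspaces
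\[
\{w_1=\cdots=w_{h-1}=\beta_0=\cdots=\beta_{N-h}=0\},\qquad 1\le h\le N+1,
\]
each of which has codimension $N$. The same holds in the second quotient, with $v_i$ in place of $w_i$.

Grade $\cB$ by degree minus weight. All variables then have positive degree, and $\cB$ is of finite type over $\Z_{(p)}$. The elements $r_1,\ldots,r_N$ are homogeneous and involve finitely many variables, so the codimension count shows that they form a regular sequence in both quotients. Homogeneous regular sequences may be permuted. Hence $(p,v_1,v_2,\ldots)$ and $(p,w_1,w_2,\ldots)$ are both regular on $\cB/(r_1,\ldots,r_N)$. By Nakayama's lemma this ring is free over $BP_*$ on either side, and $\cQ$ is the colimit of these rings.
\end{proof}

\subsection{The functor $V$}
\begin{defn}
Let $M$ be an even $BP_*$-module, and give $M_{2j}$ degree $0$ and weight $-j$. We define $V(M)$ to be the weight zero part of $\cQ\otimes M$, where the tensor product uses the right module structure of $\cQ$.
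\end{defn}

Thus $V(\Sigma^{2j}BP_*)=\cQ^j$. The left structure of $\cQ$ makes $V(M)$ an even comodule concentrated in non-negative degrees, naturally in $M$. By Proposition~\ref{prop:Q}, \emph{the functor $V$ is exact and takes free modules to flat comodules}.

Fix $n\ge1$. For $0\le j\le n$ we put
\begin{equation}\label{eq:NZ}
N^j=\coker(\check C_n^{j-1}\to\check C_n^j)\qquad\text{and}\qquad Z^j=\Sigma^{2n-2}(N^j)^\vee,
\end{equation}
and we set $N^j=Z^j=0$ for $j<0$. Then $N^0=BP_*$ and $N^n=BP_*/I_n^\infty$, and there are exact sequences
\begin{equation}\label{eq:Nseq}
0\to N^{j-1}\to\check C_n^j\to N^j\to0\qquad(0\le j\le n).
\end{equation}

\begin{prop}\label{prop:estimate}
For $0\le j\le n$ we have $\fd V(Z^j)\le n-j$.
\end{prop}
\begin{proof}
Let $\bQ=\cQ/(p,v_1,v_2,\ldots)$, and let $\bQ_d$ be its part of homological degree $d$. We regard $\bQ_d$ as a graded $BP_*$-module through the $w_i$, placing weight $a$ in degree $-2a$. By Proposition~\ref{prop:Q}, the Koszul complex of the $r_j$ resolves $\bQ$. Since the $\beta_l$ and $r_j$ have positive homological degree and weight $1$, it follows that $\bQ_d$ has a finite resolution by finitely generated free $BP_*/p$-modules, whose $s$th term is generated in degrees at most $-2s$. In particular, $\bQ_d$ is a finitely presented comodule.

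For an even module $N$, let $E^s_d(N)$ be the group of elements of $\Ext^s(\bQ_d,N)$ that raise degree by $2n-2$. Applying $V$ to a free resolution gives a flat resolution, so
\[
\Tor_s\bigl(\F_p,V(\Sigma^{2n-2}N^\vee)\bigr)_d\cong\Tor_s(\bQ_d,\Sigma^{2n-2}N^\vee)_0\cong\Hom(E^s_d(N),\Q/\Z_{(p)}).
\]
The second isomorphism holds because $\bQ_d$ has a resolution by finitely generated free $BP_*$-modules. By Lemma~\ref{lem:comod}(3), it suffices to show that $E^s_d(N^j)=0$ for $s>n-j$.

We first prove this with $\check C_n^j$ in place of $N^j$. For $j=0$, the resolution above shows that
\[
\Ext^s(\bQ_d,BP_*)\cong\Ext^{s-1}_{BP_*/p}(\bQ_d,BP_*/p)
\]
is concentrated in degrees at least $2s-2$. Hence $E^s_d(BP_*)=0$ for $s>n$.

For $j\ge1$, let $S\subseteq\{0,\ldots,n-1\}$ have $j$ elements, so that $\min S\le n-j$. The group $\Ext^s(BP_*/I_m,v_S^{-1}BP_*)$ vanishes for all $s$ if $m>\min S$, and for $s>m$ in any case. So it vanishes for $s>n-j$. Landweber's filtration of $\bQ_d$ now gives $E^s_d(\check C_n^j)=0$ for $s>n-j$.

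Finally, \eqref{eq:Nseq} yields exact sequences $E^s_d(\check C_n^j)\to E^s_d(N^j)\to E^{s+1}_d(N^{j-1})$, and the claim follows by induction on $j$.
\end{proof}

\section{Infinite loop spaces of $BP$-modules}\label{sec:loop}

We now relate $V$ to topology. We first compute the homology of an infinite loop space when $V$ takes a flat value, and then treat finite flat dimension by means of a cosimplicial resolution.

\subsection{Admissible modules}
For an even $BP$-module spectrum $M$, let $W(M)$ be the base point component of $\Omega^\infty\Sigma^2M$. Equivalently, $W(M)=\Omega^\infty\Sigma^2\tau_{\ge0}M$ is the double bar construction on $\Omega^\infty M$.

\begin{defn}
An even $BP$-module spectrum $M$ is \emph{admissible} if $V(\pi_*M)$ is flat.
\end{defn}

Even free modules are admissible, as are finite sums of admissible modules.

\begin{prop}\label{prop:W}
For admissible $M$, the module $BP_*W(M)$ has a natural exhaustive increasing filtration with successive quotients
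\[
\D^r(\Sigma^2V(\pi_*M)),\qquad r=1,2,\ldots.
\]
In particular, $BP_*W(M)$ is flat and even.
\end{prop}
\begin{proof}
Suppose first that $M$ is free. Then $\Omega^\infty M$ is a filtered colimit of finite products of spaces $\underline{BP}_{2j}$. By Theorem~\ref{thm:RW}(1), its unreduced homology is the tensor product of the group ring of a free $\Z_{(p)}$-module and a polynomial algebra on even generators. The module of indecomposables is naturally isomorphic to $V=V(\pi_*M)$, by the map that sends $q\otimes m$ to the image of $q$ under $m\colon\underline{BP}_{2j}\to\Omega^\infty M$.

The bar spectral sequence for $B\Omega^\infty M$ has $E^2$-term the exterior algebra $\Lambda(\Sigma V)$. It collapses, being generated in filtration one. The abutment is torsion-free, so classes of odd degree square to zero, and it is naturally isomorphic to $\Lambda(\Sigma V)$ as an algebra. The bar spectral sequence for $B^2\Omega^\infty M$ then has
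\[
E^2_r=\Tor_r^{\Lambda(\Sigma V)}(BP_*,BP_*),
\]
which is $\D^r(\Sigma^2V)$ when graded by total degree. It collapses because it is even. The bar filtration thus has the required properties.

Now let $M$ be admissible. Put $K_0=M$, and inductively choose an even free module $F'_s$ with a map $F'_s\to K_s$ that is surjective on homotopy, with fiber $K_{s+1}$. The maps $\Sigma^sK_s\to\Sigma^{s+1}K_{s+1}$ vanish on homotopy, so the fibers of $M\to\Sigma^{s+1}K_{s+1}$ form an exhaustive filtration of $M$ with quotients $\Sigma^sF'_s$. By the stable Dold--Kan correspondence \cite[Sec.~1.2.4]{HA}, we obtain a simplicial module $F_\bullet$ with even free terms and realization $M$, such that $\pi_*F_\bullet$ is a resolution of $\pi_*M$. The last property implies $|\tau_{\ge0}F_\bullet|\simeq\tau_{\ge0}M$. Since $\Omega^\infty$ preserves realizations of connective spectra \cite[Prop.~1.4.3.9]{HA}, we get $W(M)\simeq|W(F_\bullet)|$.

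As $V$ is exact, $V(\pi_*F_\bullet)\to V(\pi_*M)$ is a weak equivalence of degreewise flat simplicial modules. Divided powers preserve such weak equivalences \cite[Sec.~I.4.2.2]{Ill}. By the free case, the simplicial module $BP_*W(F_\bullet)$ therefore has a filtration whose quotients have homology $\D^r(\Sigma^2V(\pi_*M))$, concentrated in simplicial degree zero. So the spectral sequence of the realization collapses, and the image in $BP_*W(M)$ of the filtration on $BP_*W(F_0)$ has the stated quotients.

It remains to check naturality, including independence of the choices. Any map $M\to M'$ of admissible modules lifts, up to homotopy, to a map between the chosen free modules in simplicial degree zero. Hence it preserves the filtrations. It induces the expected map on the quotients because $\D^r(\Sigma^2V(\pi_*F_0))\to\D^r(\Sigma^2V(\pi_*M))$ is surjective.
\end{proof}

\subsection{Cosimplicial resolutions}
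Let $G$ be a $BP$-module spectrum, not necessarily even. Let $Z$ be the even part of $\pi_*G$ and let $Z'$ be the even part of $\pi_*\Sigma G$. The following factorization is the main step in the answer to Johnson's question.

\begin{prop}\label{prop:factor}
Let $n\ge1$, and suppose that $\fd V(Z)\le n$ and $\fd V(Z')\le n+1$. Let $X$ be a connected space and $f\colon BP\wedge X\to\Sigma^{2-n}G$ a map of modules. Then the composite
\[
\bar f\colon BP_*X\xrightarrow{f_*}\Sigma^{2-n}\pi_*G\longrightarrow\Sigma^{2-n}Z
\]
factors through a $BP_*$-module $U$ with the following properties.
\begin{enumerate}
\item $U$ embeds in a module of flat dimension at most $n$.
\item If $\fd V(Z)\le n-1$ and $\fd V(Z')\le n$, then $U\cong\Sigma^{2-n}V(Z)$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1: resolving $G$.} Put $G_{n+1}=\Sigma G$. For $s=n+1,n,\ldots,1$, choose an even free module $F^s$ and a map $F^s\to G_s$ that is surjective on even homotopy groups, and let $G_{s-1}$ be its fiber. Then $G_s$ is even for $s\le n$, and there is an exact sequence
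\[
0\to Z\to\pi_*G_n\to\pi_*F^{n+1}\to Z'\to0.
\]
Since $V$ is exact, the hypotheses give $\fd V(\pi_*G_n)\le n$, and then $\fd V(\pi_*G_s)\le s$ for all $s\le n$. In particular, $F^0:=G_0$ is admissible.

The connecting maps form a tower
\[
\Sigma^{-n}G=\Sigma^{-n-1}G_{n+1}\to\Sigma^{-n}G_n\to\cdots\to G_0
\]
with fibers $\Sigma^{-s}F^s$. By the Dold--Kan correspondence this is the $\Tot$-tower of a cosimplicial module $M^\bullet$, constant from stage $n+1$ on. Each $M^s$ is a finite sum of the modules $F^i$, so it is admissible. The normalization of $\pi_*M^\bullet$ is the complex $\pi_*F^0\to\cdots\to\pi_*F^{n+1}$, whose only cohomology is $Z$ in degree $n$ and $Z'$ in degree $n+1$.

\emph{Step 2: exactness.} Let $P^\bullet=\Sigma^2V(\pi_*M^\bullet)$. This is a cosimplicial flat comodule, whose only cohomology is $\Sigma^2V(Z)$ in degree $n$ and $\Sigma^2V(Z')$ in degree $n+1$. Its normalization is bounded, so there are exact sequences
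\begin{equation}\label{eq:fiber}
\Tor_{n-s}(K(t)_*,\Sigma^2V(Z))\to\pi^s(K(t)_*\otimes P^\bullet)\to\Tor_{n+1-s}(K(t)_*,\Sigma^2V(Z')).
\end{equation}
By Lemma~\ref{lem:comod}(1), the middle term vanishes whenever $s+t<n$.

Let $A^\bullet=BP_*W(M^\bullet)$. By Proposition~\ref{prop:W} it is degreewise flat and has a filtration with quotients $\D^rP^\bullet$, $r\geq1$. Lemma~\ref{lem:divided}(1) now shows that
\begin{equation}\label{eq:exact}
\pi^sA^\bullet=0\quad\text{for }s<n.
\end{equation}
Let $\bar A^\bullet$ be the normalization of $A^\bullet$, and put
\[
T=\coker(\bar A^{n-1}\to\bar A^n),\qquad U=\Sigma^{-n}\pi^nA^\bullet\subseteq\Sigma^{-n}T.
\]
By \eqref{eq:exact}, $\bar A^0\to\cdots\to\bar A^n$ is a flat resolution of $T$. This proves (1).

Under the hypotheses of (2), the outer terms of \eqref{eq:fiber} also vanish for $s=0$ and all $t$. Both parts of Lemma~\ref{lem:divided} then apply, and give $\pi^s(A^\bullet/P^\bullet)=0$ for $s\le n$. Hence $\pi^nA^\bullet\cong\pi^nP^\bullet\cong\Sigma^2V(Z)$, which proves (2).

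\emph{Step 3: the factorization.} The map $f$ is adjoint to a map of spaces
\[
X\to\Omega^\infty\Sigma^{2-n}G=\Tot\Omega^\infty\Sigma^2M^\bullet.
\]
Since $X$ is connected, the corresponding cone factors through $W(M^\bullet)$. Together with the counit of the adjunction $(\Sigma^\infty,\Omega^\infty)$, this gives module maps
\[
BP\wedge X\longrightarrow\Tot(BP\wedge W(M^\bullet))\longrightarrow\Tot\Sigma^2M^\bullet=\Sigma^{2-n}G
\]
with composite $f$. Project to the $n$th stages of the $\Tot$-towers. By \eqref{eq:exact} we have $\pi_*\Tot_n(BP\wedge W(M^\bullet))\cong\Sigma^{-n}T$, so we obtain
\[
BP_*X\longrightarrow\Sigma^{-n}T\longrightarrow\Sigma^{2-n}\pi_*G_n.
\]
The first map lands in $U$, because its image lifts to $\Tot_{n+1}$ and so consists of cocycles. The second map sends $U$ into $\Sigma^{2-n}\pi^n(\pi_*M^\bullet)=\Sigma^{2-n}Z$, because it is induced by a map of cosimplicial modules. Finally, $\pi_*G\to\pi_*G_n$ is the projection onto $Z$ followed by the inclusion. So the composite $BP_*X\to U\to\Sigma^{2-n}Z$ is $\bar f$.
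\end{proof}

\section{The vanishing theorem and Johnson's question}\label{sec:johnson}

In this section we apply Proposition~\ref{prop:factor} to the Brown--Comenetz duals of two-term pieces of the complex $\check C_n$.

\begin{thm}\label{thm:vanishing}
For every space $X$ and all $j,n\ge0$, the map $H^j_{I_{n+1}}(BP_*X)_k\to H^j_{I_n}(BP_*X)_k$ is zero for $k\le n$.
\end{thm}
\begin{proof}
The target vanishes for $j>n$, so let $j\le n$. Replacing $X$ by $\Sigma^{n-k}X$, we may assume that $k=n$. The suspension spectrum of $X$ is a wedge of copies of $S^0$ and of suspension spectra of connected spaces. The claim holds for $S^0$ by \eqref{eq:depth}, so we may assume that $X$ is connected. The case $n=0$ is then trivial, so let $n\ge1$.

Write $M=BP_*X$ and use the notation of \eqref{eq:NZ}. For every module $M'$, the group $H^j_{I_n}(M')$ is naturally a subgroup of $N^j\otimes M'$. It therefore suffices to show that every character $\chi$ of $(N^j\otimes M)_n$ vanishes on the image of $H^j_{I_{n+1}}(M)_n$.

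Realize $\check C_n^{j-1}\to\check C_n^j$ by a map between sums of the module spectra $v_S^{-1}BP$, and let $B$ be its cofiber. By \eqref{eq:Nseq}, the even part of $\pi_*B$ is $N^j$ and the odd part is $\Sigma N^{j-2}$. The long exact sequence of the cofiber shows that the product map $N^j\otimes M\to\pi_*(B\wedge X)$ is injective. We may thus extend $\chi$ to a character of $\pi_n(B\wedge X)$. This corresponds to a module map
\[
f\colon BP\wedge X\to\Sigma^nB^\vee=\Sigma^{2-n}G,\qquad G=\Sigma^{2n-2}B^\vee.
\]
For this $G$ we have $Z=Z^j$ and $Z'=Z^{j-2}$, and $\bar f\colon M\to\Sigma^n(N^j)^\vee$ is the adjoint of $\chi$.

By Proposition~\ref{prop:estimate} we have $\fd V(Z)\le n-j$. We also have $\fd V(Z')\le n$, since $Z'$ is zero unless $j\ge2$. Hence $\bar f$ factors through a module $U$ as in Proposition~\ref{prop:factor}. We claim that
\[
H^j_{I_{n+1}}(U)=0.
\]
For $j=0$ this follows from part (1) of that proposition, from \eqref{eq:depth}, and from the left exactness of $H^0_{I_{n+1}}$. For $j\ge1$, part (2) shows that $\fd U\le n-j$, and \eqref{eq:depth} applies directly.

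Since $\chi$ is adjoint to $\bar f$, it factors through $(N^j\otimes M)_n\to(N^j\otimes U)_n$. By naturality, the image of $H^j_{I_{n+1}}(M)$ in $N^j\otimes U$ is contained in that of $H^j_{I_{n+1}}(U)$, which is zero.
\end{proof}

\begin{cor}\label{cor:johnson}
If $X$ is a space and $0\ne x\in BP_kX$ with $k\le n$, then $\Ann(x)\subseteq I_n$. In particular, $BP_kX\to(v_n^{-1}BP)_kX$ is injective for $k\le n$.
\end{cor}
\begin{proof}
Let $M=BP_*X$. The map $H^0_{I_{n+1}}(M)\to H^0_{I_n}(M)$ is injective, so Theorem~\ref{thm:vanishing} gives $H^0_{I_{n+1}}(M)_k=0$. Hence there is a least $t\le n$ such that $x$ is not killed by a power of $v_t$.

The remaining argument is standard, cf.~\cite{JY}. The element $x$ lies in the subcomodule $M'\subseteq M$ of elements killed by $I_t^a$, for some $a$, and it is nonzero in $v_t^{-1}M'$. The comodule $M'$ has a finite filtration with quotients killed by $I_t$. By Lemma~\ref{lem:comod}(2), these become flat over the domain $v_t^{-1}BP_*/I_t$ after inverting $v_t$. So every homogeneous element of $BP_*$ outside $I_t$ acts injectively on $v_t^{-1}M'$, and $\Ann(x)\subseteq I_t\subseteq I_n$.
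\end{proof}

\section{Chromatic convergence}\label{sec:convergence}

In this section we prove the two convergence theorems. In each case, the transition maps of the tower of fibers vanish on homology in a range that grows with $n$, and a filtration argument converts this into a statement about homotopy.

\subsection{The chromatic tower of a space}\label{sec:top}
Let $C_nY$ be the fiber of $Y\to L_nY$, and put $C_{-1}Y=Y$. Let $\bBP$ be the fiber of the unit $S^0\to BP$. We use the following results of Ravenel and Hopkins--Ravenel; see \cite[Sec.~6]{Rav84} and \cite[Chs.~7 and 8]{Rav92}.
\begin{enumerate}
\item[(a)] $L_n$ is smashing, and $\pi_*C_{n-1}BP\cong\Sigma^{-n}BP_*/I_n^\infty$.
\item[(b)] $L_mS^0$ is $BP$-nilpotent. That is, for each $m$ there is an $s$ such that $\bBP^{\wedge s}\wedge L_mS^0\to L_mS^0$ is null.
\end{enumerate}

\begin{prop}\label{prop:BPzero}
For every space $X$ and $n\ge0$, the map $BP_kC_nX\to BP_kC_{n-1}X$ is zero for $k\le n$.
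\end{prop}
\begin{proof}
Suppose first that $BP_*X$ is flat and even. By (a) we have $BP_*C_{n-1}X\cong\Sigma^{-n}BP_*/I_n^\infty\otimes BP_*X$, and similarly for $C_n$. The source and target of the map therefore lie in degrees of opposite parity, so it is zero in all degrees.

In particular, the claim holds for $S^0$. As in the proof of Theorem~\ref{thm:vanishing}, we may now assume that $X$ is connected and that $k=n\ge1$. Let $B=C_{n-1}BP$ and $M=\Sigma^{n-2}B^\vee$. By (a) we have $\pi_*M\cong Z^n$, so $M$ is admissible by Proposition~\ref{prop:estimate}.

A character $\chi$ of $BP_nC_{n-1}X=\pi_n(B\wedge X)$ corresponds to a map $\Sigma^\infty X\to\Sigma^2M$, and hence to a map of spaces $g\colon X\to W(M)$. Thus $\chi$ factors through
\[
g_*\colon BP_nC_{n-1}X\to BP_nC_{n-1}W(M).
\]
By Proposition~\ref{prop:W}, the first paragraph applies to $W(M)$. So $\chi$ vanishes on the image of $BP_nC_nX$. Since $\chi$ was arbitrary, this image is zero.
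\end{proof}

We say that a class in $\pi_kY$ has filtration at least $s$ if it lifts to $\bBP^{\wedge s}\wedge Y$. Put $q=2p-3\ge1$. The spectrum $\bBP^{\wedge s}$ is $qs$-connective, and $BP\wedge\bBP^{\wedge s}$ is a wedge of spectra $\Sigma^aBP$ with $a\ge qs$.

\begin{lem}\label{lem:raise}
Let $X$ be a space, let $n\geq 0$, and let $y\in\pi_kC_nX$ have filtration at least $s$. If $k-qs\le n$, then the image of $y$ in $\pi_kC_{n-1}X$ has filtration at least $s+1$.
\end{lem}
\begin{proof}
Lift $y$ to $\bBP^{\wedge s}\wedge C_nX$. The map
\[
\pi_k(BP\wedge\bBP^{\wedge s}\wedge C_nX)\to\pi_k(BP\wedge\bBP^{\wedge s}\wedge C_{n-1}X)
\]
is a sum of maps $BP_{k-a}C_nX\to BP_{k-a}C_{n-1}X$ with $a\ge qs$. It is zero by Proposition~\ref{prop:BPzero}. So the image of the lift in $\bBP^{\wedge s}\wedge C_{n-1}X$ lifts further to $\bBP^{\wedge(s+1)}\wedge C_{n-1}X$.
\end{proof}

\begin{thm}\label{thm:top}
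\leavevmode
\begin{enumerate}
\item For every space $X$, the map $\pi_kX\to\pi_kL_nX$ on stable homotopy groups is injective for $k\le n$.
\item For all $k\in\Z$ and $m\ge0$, there is an $n\ge m$ such that $\pi_kC_nX\to\pi_kC_mX$ is zero for every space $X$.
\item For every space $X$, the natural map $\Sigma^\infty X\to\lim_nL_n\Sigma^\infty X$ is an equivalence.
\end{enumerate}
\end{thm}
\begin{proof}
For (1), let $y\in\pi_kC_nX$ with $k\le n$. Since $k-qs\le n-s$, Lemma~\ref{lem:raise} shows inductively that the image of $y$ in $\pi_kC_{n-s}X$ has filtration at least $s$, for $0\le s\le n+1$. Its image in $\pi_kX$ therefore lifts to $\pi_k(\bBP^{\wedge(n+1)}\wedge X)$, which vanishes by connectivity.

For (2) we may enlarge $m$ and assume $m\ge k$. Choose $s$ as in (b), and so large that $qs>k$. We claim that every class of filtration at least $s$ in $\pi_kC_mX$ is zero. Indeed, $\pi_k(\bBP^{\wedge s}\wedge X)=0$, so a lift of the class to $\bBP^{\wedge s}\wedge C_mX$ comes from $\pi_{k+1}(\bBP^{\wedge s}\wedge L_mX)$. This group maps trivially to $\pi_{k+1}L_mX$ by (a) and (b). Now put $n=m+s$, which does not depend on $X$. By Lemma~\ref{lem:raise}, the image of $\pi_kC_nX\to\pi_kC_mX$ consists of classes of filtration at least $s$.

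By (2), the towers $\{\pi_kC_nX\}_n$ are pro-zero. The Milnor sequence gives $\lim_nC_nX\simeq0$, which is (3).
\end{proof}

Parts (1) and (2), the latter applied in degree $k-1$, give the uniform statement from the introduction.

\begin{rem}
Since $L_n$ factors through the finite localization $L_n^f$, part (1) also holds for $L_n^f$, and $\Sigma^\infty X$ is a retract of $\lim_nL_n^f\Sigma^\infty X$. Our argument uses (b) and gives no information about the complementary summand.
\end{rem}

\subsection{The algebraic tower and the chromatic spectral sequence}
We recall what we need from \cite[Secs.~3 and 6--8]{BH} and \cite{BHV}. The category $\Stable_{BP_*BP}$ is compactly generated by the suspensions of $BP_*$. Write $\Ext^{s,t}(Y)$ for the bigraded homotopy groups of an object $Y$; for a comodule these are the groups $\Ext^{s,t}_{BP_*BP}(BP_*,Y)$.

For a comodule $M$ there is a tower of fiber sequences $\Gamma_nM\to M\to L_nM$, with $\Gamma_{-1}M=M$. The cohomology of $\Gamma_nM$ is $H^*_{I_{n+1}}(M)$, compatibly with the transition maps. This object is coconnective, so there is a natural convergent spectral sequence
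\begin{equation}\label{eq:hyper}
E_2^{a,j}=\Ext^{a,t}(H^j_{I_{n+1}}(M))\Longrightarrow\Ext^{a+j,t}(\Gamma_nM),\qquad a,j\ge0.
\end{equation}
Finally, $\Ext^{s,t}(L_nM)\cong\Ext^{s,t}_{E(n)_*E(n)}(E(n)_*,E(n)_*\otimes M)$.

\begin{thm}\label{thm:alg}
Let $X$ be a space and $M=BP_*X$.
\begin{enumerate}
\item If $m\geq\max(t,0)$ and $s\ge0$, then $\Ext^{s,t}(\Gamma_{m+s+1}M)\to\Ext^{s,t}(\Gamma_mM)$ is zero.
\item The natural map $M\to\lim_nL_nM$ is an equivalence in $\Stable_{BP_*BP}$.
\item The map $\Ext^{s,t}_{BP_*BP}(BP_*,BP_*X)\to\Ext^{s,t}_{E(n)_*E(n)}(E(n)_*,E(n)_*X)$ is injective for $t\le n$.
\end{enumerate}
\end{thm}
\begin{proof}
The $a$th term of the normalized cobar complex of a comodule $N$ is, in internal degree $t$, naturally a sum of groups $N_i$ with $i\le t-2(p-1)a$. By Theorem~\ref{thm:vanishing}, the map $\Gamma_nM\to\Gamma_{n-1}M$ therefore induces zero on the term $E_2^{a,j}$ of \eqref{eq:hyper} whenever $t-2(p-1)a\le n$. In that case it sends classes of filtration at least $a$ to classes of filtration at least $a+1$.

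Classes of filtration at least $s+1$ in $\Ext^{s,t}$ vanish, which proves (1). The groups $\Ext^{s,t}(\Gamma_nM)$ vanish for $s<0$, so all the towers $\{\Ext^{s,t}(\Gamma_nM)\}_n$ are pro-zero. Hence $\lim_n\Gamma_nM\simeq0$, which is (2).

For (3), let $t\le n$. As in the proof of Theorem~\ref{thm:top}(1), the image of $\Ext^{s,t}(\Gamma_nM)$ in $\Ext^{s,t}(\Gamma_{-1}M)$ has filtration at least $n+1$. It is therefore zero if $s\le n$. If $s>n$, then $t<2(p-1)s$, and $\Ext^{s,t}(M)=0$ because $M$ is concentrated in non-negative degrees.
\end{proof}

The chromatic spectral sequence of \cite[Sec.~8]{BH} is the spectral sequence of the tower $\{L_nM\}$. Its layers are the derived tensor products $\Sigma^{-n}v_n^{-1}BP_*/I_n^\infty\otimes^{\mathbb L}M$, where the shift is homological. Part (1) of the theorem gives its convergence.

\begin{cor}
For every space $X$, the towers $\{\Ext^{s,t}(L_nBP_*X)\}_n$ are pro-isomorphic to the constant towers $\Ext^{s,t}(BP_*X)$. Hence the chromatic spectral sequence
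\[
E_1^{n,s,t}=\Ext^{s,t}\bigl(v_n^{-1}BP_*/I_n^\infty\otimes^{\mathbb L}BP_*X\bigr)\Longrightarrow\Ext^{s+n,t}_{BP_*BP}(BP_*,BP_*X)
\]
converges completely to the $E_2$-term of the Adams--Novikov spectral sequence of $\Sigma^\infty X$.
\end{cor}

\end{document}
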